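\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{{\rm B}}
\newcommand{\EO}{{\rm EO}}
\newcommand{\one}{{\bf 1}}
\newcommand{\F}{{\cal F}}
\newcommand{\U}{{\cal U}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SFM}{{\sf SFM}}
\newcommand{\Correct}{{\sf Correct}}

\begin{document}
\title{A Subquadratic Algorithm for Minimizing\\
Polynomially Bounded Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that exactly minimizes an integer-valued
submodular function on $n$ elements with $n^{3/2+o(1)}$ function evaluations,
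provided that the function values are bounded by a polynomial in $n$. The best
previous bound for this class was $O(n^2\log n)$. The evaluations are made in
$n^{1/2+o(1)}$ adaptive rounds, and the rest of the computation takes
$O(n^{2.88})$ arithmetic operations. The algorithm is a scaling scheme for a
Gaussian smoothing of the Lov\'asz extension. The Hessian of the smoothed
function is a graph Laplacian built from exchange capacities, and we show how
to sample its edges with few evaluations each.
\end{abstract}

\section{Introduction}
Gr\"otschel, Lov\'asz, and Schrijver~\cite{GLS81,GLS88} used the ellipsoid
method to minimize submodular functions in polynomial, and then in strongly
polynomial, time. Combinatorial algorithms were found independently by Iwata,
Fleischer, and Fujishige~\cite{IFF} and by Schrijver~\cite{Sch}. The number of
function evaluations has since been reduced many times, but it has stayed at
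least quadratic except for functions with small values.

Let $V$ be a set of $n$ elements. We call $f:2^V\to\R$ {\em submodular} if
\[
f(X)+f(Y)\ge f(X\cup Y)+f(X\cap Y)\qquad(X,Y\subseteq V),
\]
and we normalize $f(\emptyset)=0$. The {\em base polyhedron} $\B(f)$ consists of
the vectors $y\in\R^V$, called {\em bases}, with $y(V)=f(V)$ and $y(X)\le f(X)$
for all $X$, where $y(X)=\sum_{i\in X}y_i$. The function is given by an oracle
that takes time $\EO$ per evaluation. When $f$ is integer-valued, $M$ denotes
an upper bound on $|f(X)|$.

The scaling algorithm of \cite{IFF} takes $O(n^5\log(nM))$ time, and its
strongly polynomial version takes $O(n^7\log n)$ time. Orlin~\cite{Orlin} gave
a combinatorial algorithm running in $O(n^5\EO+n^6)$ time, and
Kamiyama~\cite{Kam} reached the same bound with additions, subtractions, and
comparisons only. Cutting plane methods are faster. Lee, Sidford, and
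Wong~\cite{LSW} obtained the bound $O(n^2\log(nM)\,\EO+n^3\log^{O(1)}(nM))$.
Following work of Jiang~\cite{Jiang}, Ene and Nguyen~\cite{EN} recently obtained
the strongly polynomial bound $O(n^2\log n\,\EO+n^3\log^{O(1)}n)$, which is the
best to date.

Fewer evaluations are known to suffice when $M$ is small. Chakrabarty, Lee,
Sidford, and Wong~\cite{CLSW} needed $nM^3$ evaluations, and Axelrod, Liu, and
Sidford~\cite{ALS} reduced this to $nM^2$, both up to logarithmic factors. The
latter bound is subquadratic only for $M$ below $\sqrt n$. For parallel
algorithms with polynomially many evaluations, Chakrabarty, Graur, Jiang, and
Sidford~\cite{CGJS23} showed that about $n^{1/3}M^{2/3}$ adaptive rounds
suffice, which is sublinear only for $M$ below $n$. Bounds of about $n^{3/2}$
evaluations have been obtained for the cut function of an unweighted graph; see
\cite{Cut} and its references.

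In this paper we give a randomized algorithm that finds a minimizer of any
integer-valued submodular function in time
\[
\bigl(n^{3/2}\,\EO+n^{\omega+1/2}\bigr)\cdot
\exp O\Bigl(\sqrt{\log(nM)\log\log(nM)}\Bigr),
\]
where $\omega<2.372$ is an exponent of matrix multiplication
(Theorem~\ref{th:int}). The last factor is $n^{o(1)}$ whenever
$\log M=o(\log^2n/\log\log n)$, and in particular when $M$ is polynomial in
$n$. In this range the algorithm improves both terms of the bounds in
\cite{LSW,EN} by a power of $n$. It also needs only $n^{1/2+o(1)}$ rounds, to be
compared with the lower bound of about $n^{1/3}$ by Chakrabarty, Chen, and
Khanna~\cite{CCK}. For a real-valued function, the same bounds hold for finding
a set within $n^{-c}\max|f|$ of the minimum, for any constant $c$. The
algorithm is neither combinatorial nor strongly polynomial, and for
unrestricted values the bound of \cite{EN} remains the best.

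A method that sees $f$ only through greedy extreme bases needs $\Omega(n)$ of
them, at $n$ evaluations each~\cite{CLSW}. We use second-order information
instead. We smooth the Lov\'asz extension by Gaussian noise and adapt the
covariance of the noise to the inverse Hessian of the smoothed function. The
accuracy can then be doubled in about $\sqrt n$ steps, as in an interior point
method. The Hessian is a Laplacian whose edge weights are averages of exchange
capacities, so about $n$ sampled edges suffice for one step.

The main difficulty lies in the sampling. At a given point, a single exchange
between two unpredictable elements may carry a constant fraction of the total
weight, and it has to be found without computing the whole extreme base. To
overcome this, we bound the slack of a level set by the density of elements
near its threshold. This bound lets us find exchanges with the right
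probabilities by binary search and rejection.

Several ingredients are borrowed. Smoothing by random perturbation is a
standard device~\cite{DBW}, and the joint convexity of a Gaussian average in
the mean and a square root of the covariance is used in variational
inference~\cite{CB}. We control the covariance with an exponential potential, as
Lee and Sidford~\cite{LS} control their weights. Tracking a gradient by unbiased
estimates of its increments follows \cite{SARAH}. Sampling from monotone
differences of extreme bases by binary search is due to \cite{CLSW}.

Section~\ref{sec:prl} collects the facts we need on submodular functions and
Gaussian measures. Section~\ref{sec:sa} describes and analyzes the scaling
algorithm, assuming an estimation lemma. Section~\ref{sec:samp} proves that
lemma. Section~\ref{sec:cr} discusses consequences and open problems.

\section{Preliminaries}\label{sec:prl}
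Until Theorem~\ref{th:int}, we assume that $f$ is real-valued with $|f|\le1$,
and we seek $X$ with $f(X)\le\min f+\epsilon$ for a given $\epsilon\in(0,1)$.
Arithmetic on reals, elementary functions, and uniform and Gaussian random
numbers have unit cost.

Let $\ell$ be the larger of $\lceil\log(n/\epsilon)\rceil$ and a sufficiently
large absolute constant, and put
\[
\Lambda=\exp\sqrt{\ell\log\ell},\qquad k=\ell^7,\qquad K=\ell^{11}.
\]
The notation $\tO$ hides powers of $\ell$. Since $\ell$ is large, every
$\tO(1)$ below is at most $\Lambda$, and every $\Lambda^{O(1)}$ is at most
$e^{\ell/2}$. A number is {\em moderate} if its absolute value is at most
$e^{O(\ell)}$, and {\em negligible} if it is at most $e^{-\Omega(\ell^2)}$. A
Gaussian $N(x,\Sigma)$ is moderate if $\|x\|$, $\|\Sigma\|$, and
$\|\Sigma^{-1}\|$ are. For matrices, $\|\cdot\|$ is the operator norm and
$\|\cdot\|_F$ the Frobenius norm. We write $\|u\|_P^2=u^\top Pu$, and
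$\|(u,B)\|^2=\|u\|^2+\|B\|_F^2$ for a vector $u$ and a matrix $B$. A symmetric
matrix is {\em dominant} if its off-diagonal entries are nonpositive and its
row sums are nonnegative.

We use two consequences of the matrix Bernstein and Chernoff
inequalities~\cite{Tropp}. Both hold in moderate dimension, except with
negligible probability. First, the average of $N$ independent copies of a
vector $X$ with $\|X\|\le a$ and $\E\|X\|^2\le v$ is within
$O(\ell\sqrt{v/N}+\ell^2a/N)$ of $\E X$. The same is true of a symmetric matrix
with $\|\E X^2\|\le v$. Second, a sum of independent positive semidefinite
matrices of norm at most one is $\succeq I$ if its expectation is
$\succeq\ell^2I$.

For $z\in\R^V$, let $[z>t]=\{i\mid z_i>t\}$. Let $g(z)$ be the extreme base that
the greedy algorithm of Edmonds~\cite{Edm} generates, with $n$ evaluations, from
the ordering of $V$ by decreasing $z_i$. The {\em Lov\'asz
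extension}~\cite{Lov} is the convex function
$\hat f(z)=\max\{\ip yz\mid y\in\B(f)\}=\ip{g(z)}z$, and $g(z)$ is a subgradient
at $z$. For a base $y$, the {\em slack} $h(X)=f(X)-y(X)$ is submodular, takes
values in $[0,3]$, and vanishes at $\emptyset$ and $V$. It satisfies
\begin{equation}\label{eq:slack}
\hat h(z):=\hat f(z)-\ip yz=\int_{-\infty}^{\infty}h([z>t])\,dt .
\end{equation}
It follows that $h(X\cup Y)$ and $h(X\cap Y)$ are at most $h(X)+h(Y)$, and that
$\hat f(z\vee z')+\hat f(z\wedge z')\le\hat f(z)+\hat f(z')$ for the
coordinatewise maximum and minimum.

For a pair $e=\{i,j\}$, taken in a fixed order, let $b_e=\chi_i-\chi_j$ be the
difference of unit vectors and write $z_e=z_i-z_j$. If $y_i=y_j$ is the only tie
in $y$, put $S=[y>y_i]$ and
\[
\beta_e(y)=f(S+i)+f(S+j)-f(S)-f(S+i+j)\in[0,4].
\]
This is the exchange capacity of two consecutive elements~\cite{IFF}: when $z_e$
turns positive at $y$, the base $g(z)$ jumps by $\beta_e(y)b_e$. Let $\nu_e$ be
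the measure on the hyperplane $y_i=y_j$ that has density $\beta_e$ in the
coordinates $(y_m)_{m\ne j}$. In the sense of distributions,
$\nabla^2\hat f=\sum_eb_eb_e^\top\nu_e$. The identities involving $\nu_e$ below
follow by mollifying $\hat f$ and passing to the limit. If $\gamma$ is the
density of $z\sim N(x,\Sigma)$, then the Hessian of $\E\hat f(z)$ with respect
to $x$ is the Laplacian
\[
H(\gamma)=\sum_e\Bigl(\int\gamma\,d\nu_e\Bigr)b_eb_e^\top .
\]

\begin{lemma}\label{lem:tail}
Let $\gamma$ be the density of a moderate Gaussian $N(x,\Sigma)$.
\begin{itemize}
\item[\rm(i)] We have $\int\gamma\,d\nu_e\le2/\|b_e\|_\Sigma$.
\item[\rm(ii)] For any vector $a$, the set of $y$ with
$|\ip a{y-x}|>\ell\|a\|_\Sigma$ has negligible measure under $\gamma\nu_e$, even
when weighted by a quadratic polynomial with moderate coefficients.
\item[\rm(iii)] If $\gamma'$ is the density of $N(x+u,\Sigma)$ and
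$\|u\|_{\Sigma^{-1}}=O(\ell^{-2})$, then $H(\gamma')\preceq2H(\gamma)$ up to a
negligible multiple of $I$.
\end{itemize}
\end{lemma}
\begin{proof}
The measure $\gamma\nu_e$ is at most the law of $z$ conditioned on $z_e=0$,
multiplied by four times the density of $z_e$ at zero. This gives (i). If
$|x_e|>\ell\|b_e\|_\Sigma/2$, that density is negligible. Otherwise
$\ip a{z-x}$ is conditionally Gaussian, with mean at most $\ell\|a\|_\Sigma/2$ in
absolute value and variance at most $\|a\|_\Sigma^2$. This gives (ii). For
(iii), apply (ii) to $\gamma'$ with $a=\Sigma^{-1}u$. Outside the exceptional
set we have $\gamma'\le2\gamma$.
\end{proof}

We work with $F(z)=\hat f(z)+\|z\|^2/2$ and denote its minimizer by $x^*$. The
vector $-x^*$ is the minimum-norm base of Fujishige~\cite{Fuji}, and the next
lemma is the usual way to round.

\begin{lemma}\label{lem:round}
If $F(x)\le F(x^*)+r^2$ with $r>0$, then some level set $X=[x>t]$ satisfies
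$f(X)\le\min f+4nr$.
\end{lemma}
\begin{proof}
By optimality, $y=-x^*$ is a base with $\hat f(x^*)=\ip y{x^*}$. For its slack
$h$ we get $F(x)-F(x^*)=\hat h(x)+\|x-x^*\|^2/2$. Hence $\|x-x^*\|\le2r$, and by
(\ref{eq:slack}) some $t\in[0,r]$ has $h(X)\le r$. Now $y_i\le2r$ on $X$ and
$y_i\ge-3r$ outside $X$. Therefore $f(X)\le y(X)+r\le y(Y)+4nr\le f(Y)+4nr$ for
every $Y$.
\end{proof}

\section{A Scaling Algorithm}\label{sec:sa}

\subsection{Algorithm Outline}
Let $J=\lceil20\sqrt{\ell/\log\ell}\,\rceil$ and $r_j=K^j$, so that
$\Lambda^J\ge e^{20\ell}$ and $r_{J+1}=\Lambda^{O(1)}$. Let $p_0,\dots,p_J$ be
probabilities proportional to $\Lambda^{-j}$. For $x\in\R^V$ and a square matrix
$C$, define
\[
G(x,C)=\sum_{j=0}^Jp_j\,\E F(x+r_jC\xi),\qquad\xi\sim N(0,I).
\]
The function $G$ is jointly convex, it is smooth where $C$ is nonsingular, and
$G(x,0)=F(x)\le G(x,C)$. We mix several levels of noise because the curvature at
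one level will bound the rare events at the level below.

A {\em state} is a triple $(x,C,\delta)$, where $\delta>0$ is the scaling
parameter. Let $\gamma_j$ be the density of $N(x,r_j^2CC^\top)$ and put
$H_j=H(\gamma_j)$. In local coordinates $w=(u,B)$, define
\[
\Phi(u,B)=G\bigl(x+Cu,\,C(I+B)\bigr)/\delta,\qquad
\theta=\nabla_u\Phi(0),\qquad A=\nabla_B\Phi(0).
\]
Gaussian integration by parts gives
\begin{equation}\label{eq:A}
A=\frac1\delta\sum_{j=0}^Jp_jr_j^2\,C^\top(H_j+I)C .
\end{equation}
The analysis also uses $\rho=\ip{\nabla_xG(x,C)}{x-x^*}$, which the algorithm
does not know. Convexity of $G$ between $(x,C)$ and $(x^*,0)$ yields
\begin{equation}\label{eq:gap}
0\le F(x)-F(x^*)\le\rho+\delta\tr A .
\end{equation}

The algorithm lowers $\delta$ from $e^{10\ell}$ to $e^{-10\ell}$, while keeping
$A$ close to $I$ and $\rho$ below $n\delta\Lambda^{O(1)}$. Each iteration moves
$C$ against the gradient of
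\[
\Psi(A)=\tr\cosh(\mu(A-I)),\qquad
W=\nabla\Psi(A)=\mu\sinh(\mu(A-I)),\qquad\mu=24\ell .
\]
It then moves $x$ so that $\nabla_xG$ shrinks by a factor $1-\alpha$ in
expectation. Since $\rho$ is linear in the gradient, errors of mean zero do not
increase its expectation, even though $x-x^*$ may be long in local coordinates.

\subsection{Algorithm Details}
We call a state {\em admissible} if
\[
e^{-11\ell}\le\delta\le e^{10\ell},\qquad\|x\|\le e^{8\ell},\qquad
I/2\preceq A\preceq2I,
\]
and {\em centered} if in addition $\|x\|\le e^{7\ell}$ and $\|A-I\|\le1/8$.

\begin{lemma}\label{lem:smooth}
{\rm(i)} At an admissible state, $\gamma_j$ is moderate and
$r_j^2C^\top H_jC\preceq4\Lambda^j\delta I$ for $j=0,\dots,J+1$.

{\rm(ii)} If the state is centered and $\|w\|\le1/\Lambda$, then
$(x+Cu,C(I+B),\delta)$ is admissible, and
\[
0\preceq\nabla^2\Phi(w)\preceq\tO(1)I,\qquad
I/(4r_J^2)\preceq\nabla_u^2\Phi(w)\preceq4I .
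\]
\end{lemma}
\begin{proof}
(i) By (\ref{eq:A}), $\|C\|^2\le2\delta$. Let $s$ be the least singular value of
$C$. Testing (\ref{eq:A}) on the corresponding singular vector and using
Lemma~\ref{lem:tail}(i), whose proof needs no moderateness, we get
$\delta/2\le r_J^2s^2+2n^2r_Js$. So $1/s$ is moderate. For $j\le J$ the matrix
inequality follows from (\ref{eq:A}) and $p_j\ge\Lambda^{-j}/2$. For $j=J+1$,
Lemma~\ref{lem:tail}(i) bounds the left-hand side by
$n^2r_j\max_e\|C^\top b_e\|\,I\preceq e^{9\ell}I\preceq\Lambda^J\delta I$.

(ii) Put $c_e=C^\top b_e$. At any admissible state,
\begin{equation}\label{eq:hess}
\begin{split}
w^\top\nabla^2\Phi(0)w=\frac1\delta\sum_{j=0}^Jp_j\Bigl(
&\sum_e\int\ip{c_e}{u+BC^{-1}(y-x)}^2\gamma_j(y)\,d\nu_e(y)\\
&+\|Cu\|^2+r_j^2\|CB\|_F^2\Bigr).
\end{split}
\end{equation}
By Lemma~\ref{lem:tail}(ii), we may bound $|\ip{c_e}{BC^{-1}(y-x)}|$ by
$\ell r_j\|B^\top c_e\|$, at the cost of a negligible multiple of $\|B\|_F^2$.
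Comparison with (\ref{eq:A}) then bounds (\ref{eq:hess}) by
$2u^\top Au+3\ell^2\tr(B^\top AB)=\tO(\|w\|^2)$. The same comparison gives
$A/r_J^2\preceq\nabla_u^2\Phi(0)\preceq A$.

The local coordinates of the state at $w$ differ from ours by the factor $I+B$.
So the claimed Hessian bounds hold along the segment from $0$ to $w$ as long as
the states on it are admissible. The matrix (\ref{eq:A}) of the state at $w$ is
$(I+B)^\top\nabla_B\Phi(w)$, which is then within $\tO(\|w\|)$ of $A$. By
continuity, admissibility is never lost.
\end{proof}

Put $\kappa=\Lambda r_J^2$ and $\eta=\kappa^{-5}$. We say that a procedure
{\em estimates $a$ to within $r$} if, outside an event of negligible
probability, its output agrees with a random variable $X$ such that
$\|X-a\|\le r$ always and $\|\E X-a\|$ is negligible. In the analysis we replace
each output by this $X$. The following lemma is proved in
Section~\ref{sec:samp}.

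\begin{lemma}\label{lem:est}
Suppose that we are given an admissible state and a dominant matrix $Q$ with
$I/2\preceq C^\top QC\preceq2I$. With $n\Lambda^{O(1)}$ evaluations in
$\Lambda^{O(1)}$ rounds, and $n^\omega\Lambda^{O(1)}$ arithmetic operations, we
can estimate
\begin{itemize}
\item[\rm(i)] the vector $\theta$ to within $\eta\sqrt n$;
\item[\rm(ii)] the matrix $A$ to within $\eta$, by $C^\top Q'C$ with $Q'$
dominant;
\item[\rm(iii)] the $u$-component of $\nabla^2\Phi(0)w$ to within $\eta\|w\|$,
for any given $w$ with $\|w\|\le1$.
\end{itemize}
\end{lemma}

Suppose that the state is centered and $\|w\|,\|w'\|\le1/\Lambda$. The increment
$\nabla_u\Phi(w')-\nabla_u\Phi(w)$ is the mean of the $u$-component of
$\nabla^2\Phi\cdot(w'-w)$ at a uniformly random point of the segment. Apply
(iii) at $\lceil\eta^{-3}\rceil$ independent such points, change coordinates,
and average. Each term has norm $\tO(\|w'-w\|)$, so this estimates the increment
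to within $\eta\|w'-w\|$. We denote the estimate by ${\sf Diff}(w,w')$.

The algorithm is given in Figure~\ref{fig:sfm}. Every estimate uses fresh
randomness. In particular, $\alpha$ is fixed before $\hat\theta$ is drawn. The
matrix $Q$ computed at a centered state satisfies the hypothesis of
Lemma~\ref{lem:est} at all states with $\|w\|\le1/\Lambda$, and hence until it
is replaced in the next iteration.

\begin{figure}[t]
\framebox[\textwidth]{\parbox{0.95\textwidth}{
\begin{tabbing}
***\=***\=\kill
$\SFM(f,\epsilon)$:\\
{\bf Initialization:}\\
\> $\delta\gets e^{10\ell}$, \ $x\gets0$, \
$c\gets(\delta/\sum_jp_jr_j^2)^{1/2}$, \ $C\gets cI$, \ $Q\gets c^{-2}I$\\
{\bf While} $\delta>e^{-10\ell}$ {\bf do}\\
\> Compute estimates $\tilde\theta$ of $\theta$ and $\hat A=C^\top Q'C$ of $A$,
and set $Q\gets Q'$.\\
\> $\hat W\gets\mu\sinh(\mu(\hat A-I))$, \
$\alpha\gets\eta/(\sqrt n+\|(\tilde\theta,\hat W)\|)$\\
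\> Compute a second estimate $\hat\theta$ of $\theta$.\\
\> $d\gets-\alpha\hat\theta$, \ $B\gets-\alpha\hat W$, \
$u\gets\Correct(d,B)$\\
\> $x\gets x+Cu$, \ $C\gets C(I+B)$, \ $\delta\gets\delta/(1+\eta\alpha)$\\
{\bf Return} a level set of $x$ with the least value of $f$.\\[2mm]
$\Correct(d,B)$:\\
\> $u\gets0$, \ $q\gets{\sf Diff}((0,0),(0,B))-d$\\
\> {\bf Repeat} $\lceil\kappa\ell^2\rceil$ times\\
\>\> $u'\gets u-q/4$, \ $q\gets q+{\sf Diff}((u,B),(u',B))$, \ $u\gets u'$\\
\> {\bf Return} $u$.
\end{tabbing}}}
\caption{The scaling algorithm.}\label{fig:sfm}
\end{figure}

\subsection{Correctness and Complexity}
Consider an iteration that starts at a centered state. Write
\[
m=\|(d,B)\|,\qquad\theta'=\nabla_u\Phi(u,B),\qquad
\Theta=\nabla_B\Phi(u,B),\qquad A'=(I+B)\Theta,
\]
where $u$ is the output of $\Correct$. The choice of $\alpha$ ensures
$m\le2\eta$.

\begin{lemma}\label{lem:corr}
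The norms of $(u,A'-A)$ and $\theta'-\theta$ are at most $\kappa m$. The error
$\theta'-\theta-d$ has norm at most $\eta\kappa m$, and its expectation given
$(d,B)$ is negligible.
\end{lemma}
\begin{proof}
Initially $\|q\|=\tO(m)$. A repetition replaces $q$ by $(I-\bar H/4)q$ plus an
error of norm at most $\eta\|q\|$, where $\bar H$ is an average of
$\nabla_u^2\Phi$ over a segment. By Lemma~\ref{lem:smooth}(ii), $\|q\|$ shrinks
by a factor $1-1/(20r_J^2)$. The total length of the moves is therefore
$\tO(r_J^2m)<1/\Lambda$, which justifies the use of that lemma and gives the
first claim. The final $q$ is a negligible multiple of $m$. Finally,
$\theta'-\theta-d$ equals the final $q$ minus the sum of the errors of all calls
to ${\sf Diff}$, and each error has negligible conditional mean.
\end{proof}

We measure progress by $\Pi=\rho/\delta+\Psi(A)$, and we put
$R=\sqrt n+\|(\theta,W)\|$.

\begin{lemma}\label{lem:drift}
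We have $\eta/2\le\alpha R\le2\eta$. Given the history up to the choice of
$\alpha$, the expected change of $\Pi$ in the iteration is at most
$4\alpha n-\alpha R^2/(4\Lambda)$.
\end{lemma}
\begin{proof}
Note that $\|\cosh(\mu(A-I))\|_F\le R$. For symmetric $X$ and $Y$ with
$\|X-Y\|\le1$ we have $\|e^X-e^Y\|_F=O(\|X-Y\|\,\|e^X\|_F)$, by the identity
$e^X-e^Y=\int_0^1e^{tX}(X-Y)e^{(1-t)Y}dt$ and the inequalities of H\"older and
Weyl. Hence $\hat a=(\hat\theta,\hat W)$ and $(\tilde\theta,\hat W)$ are both
within $\Lambda\eta R$ of $a=(\theta,W)$. This gives the bounds on $\alpha R$,
as well as
\[
m=\alpha\|\hat a\|\le2\alpha R,\qquad\|\hat a\|^2\ge0.4R^2-n .
\]

Let $w=(u,B)$. We have $(\theta'-\theta,\Theta-A)=\bar Hw$ for an averaged
Hessian with $0\preceq\bar H\preceq\tO(1)I$. Consequently,
\[
\ip{\theta'-\theta}u+\ip{\Theta-A}B=w^\top\bar Hw\ge
\|\theta'-\theta\|^2/\tO(1).
\]
Also $\ip B{B\Theta}\ge\|B\|_F^2/2$, because $B$ is symmetric and
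$\|\Theta-I\|\le1/2$. Add these two inequalities and replace $\theta'-\theta$ by
$d$, using Lemma~\ref{lem:corr}. For $Y=(u,A'-A)$ we obtain
\[
\ip{(d,B)}Y\ge m^2/\tO(1)-2\eta\kappa^2m^2\ge m^2/\Lambda .
\]
Since $(d,B)=-\alpha\hat a$, it follows that
\begin{equation}\label{eq:descent}
\ip\theta u+\ip W{A'-A}\le-\frac{\alpha\|\hat a\|^2}\Lambda+\Lambda\eta R\,\kappa m
\le\alpha n-\frac{\alpha R^2}{3\Lambda}.
\end{equation}

The new value of $A$ is $A+D=(1+\eta\alpha)A'$, where
$\|D\|_F\le3\kappa\alpha R\le1/\mu$. We use the Golden--Thompson inequality
$\tr e^{X+X'}\le\tr(e^Xe^{X'})$ and the bound
$e^{\pm\mu D}\preceq I\pm\mu D+\mu^2D^2$. They give
\begin{equation}\label{eq:psi}
\Psi(A+D)-\Psi(A)\le\ip WD+\mu^2R\|D\|_F^2
\le\ip W{A'-A}+O(\eta\kappa^3)\alpha R^2 .
\end{equation}
The new value of $\rho/\delta$ is $1+\eta\alpha$ times
\[
\rho/\delta+\ip{\theta'-\theta}{C^{-1}(x-x^*)}+\ip\theta u+\ip{\theta'-\theta}u .
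\]
The vector $C^{-1}(x-x^*)$ is moderate, and $\E(\theta'-\theta)=-\alpha\theta$
up to a negligible error. So the first two terms have expectation
$(1-\alpha)\rho/\delta$, up to a negligible error. The product
$(1+\eta\alpha)(1-\alpha)$ lies in $[1-\alpha,1]$, and $\rho/\delta\ge-2n$ by
(\ref{eq:gap}). The last term and $\eta\alpha\ip\theta u$ are
$O(\eta\kappa^2)\alpha R^2$. Thus the expected change of $\rho/\delta$ is at
most
\[
2\alpha n+\E\ip\theta u+O(\eta\kappa^2)\alpha R^2
\]
plus a negligible amount. Add (\ref{eq:psi}) and apply (\ref{eq:descent}). The
error terms are absorbed, since $\eta\kappa^3\le\Lambda^{-2}$ and $1/\alpha$ is
moderate.
\end{proof}

\begin{theorem}\label{th:real}
Let $f$ be submodular with $|f|\le1$. With probability at least $2/3$,
Algorithm $\SFM$ finds $X$ with $f(X)\le\min f+\epsilon$ using
$n^{3/2}\Lambda^{O(1)}$ evaluations in $n^{1/2}\Lambda^{O(1)}$ rounds, and
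$n^{\omega+1/2}\Lambda^{O(1)}$ arithmetic operations.
\end{theorem}
\begin{proof}
At the initial state, Lemma~\ref{lem:tail}(i) gives
$\|A-I\|\le2n^2/\sqrt\delta\le1/\mu$, and $|\rho|\le4n$. So the state is
centered and $\Pi\le3n$. Follow the algorithm until it ends or first reaches a
state that is not centered. The updates of $\delta$ show that the step sizes sum
to at most $50\ell/\eta$. After $t$ iterations, let
\[
Z_t=\Pi+2n+\Bigl(\frac{200n\ell}\eta-4n\sum_{s\le t}\alpha_s\Bigr)
+\sum_{s\le t}\frac{\alpha_sR_s^2}{4\Lambda}.
\]
By Lemma~\ref{lem:corr}, $\tr A\le2n$ even at the last state, so
$\rho/\delta+2n\ge0$ throughout. By Lemma~\ref{lem:drift}, $Z_t$ is a
nonnegative supermartingale. With probability at least $0.9$ it therefore never
exceeds $10Z_0=O(n\ell/\eta)\le e^{2\ell}$.

On this event, $\Psi(A)\le e^{2\ell}$ implies $\|A-I\|\le3\ell/\mu=1/8$, and
(\ref{eq:gap}) implies $F(x)-F(x^*)\le e^{3\ell}\delta$. As
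$\|x-x^*\|^2\le2(F(x)-F(x^*))$ and $\|x^*\|\le2\sqrt n$, we get
$\|x\|\le e^{7\ell}$. Hence every state is centered. Each iteration has
$\alpha R^2\ge\eta\sqrt n/2$, so the bound on $Z_t$ allows only
$O(\Lambda\ell\sqrt n/\eta^2)$ iterations. At the end
$F(x)-F(x^*)\le e^{-7\ell}$, and Lemma~\ref{lem:round} shows that the output is
within $\epsilon$ of the minimum.

An iteration invokes Lemma~\ref{lem:est} $\Lambda^{O(1)}$ times. It also
computes $\hat W$, to negligible error, from $O(\ell^2)$ terms of a Taylor
series. The total probability that some estimate differs from its idealized
version is negligible.
\end{proof}

We stop the algorithm if it exceeds these bounds. The failure probability
decreases exponentially if we run independent copies and keep the best set.
Applying Theorem~\ref{th:real} to $f/M$ with $\epsilon=1/(2M)$ gives our main
result.

\begin{theorem}\label{th:int}
Let $f$ be an integer-valued submodular function with $|f|\le M$, and put
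$L=\exp\sqrt{\log(nM)\log\log(nM)}$, where $nM\ge3$. With probability at least
$2/3$, a minimizer of $f$ can be found with $n^{3/2}L^{O(1)}$ evaluations in
$n^{1/2}L^{O(1)}$ rounds, and $n^{\omega+1/2}L^{O(1)}$ arithmetic
operations.\qed
\end{theorem}

\section{A Sampling Algorithm}\label{sec:samp}
This section proves Lemma~\ref{lem:est}. We treat each level of noise
separately, in the following setting. We have a moderate Gaussian $N(x,\Sigma)$
with density $\gamma^\circ$, a dominant matrix $Q$, and a number $\tau>0$ such
that $\tau$ and $1/\tau$ are moderate and
\begin{equation}\label{eq:setting}
H:=H(\gamma^\circ)\preceq\tau\Sigma^{-1},\qquad
\Sigma^{-1}/2\preceq Q\preceq2\Sigma^{-1}.
\end{equation}
Our aim is to sample from the measures $\gamma\nu_e$, where $\gamma$ is the
density of the narrower Gaussian $N(x,\Sigma/K^2)$. We write
$\sigma_e=\|b_e\|_\Sigma$ and $w_e=\int\gamma^\circ d\nu_e$.

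\subsection{Local Directions}
A family of vectors has {\em overlap} $k$ if each element of $V$ lies in the
support of at most $k$ of them.

\begin{lemma}\label{lem:frame}
Except with negligible probability, we can construct without evaluations a
family $\F$ of nonnegative vectors with overlap $k$, such that $v^\top Qv\le1$
for all $v\in\F$ and $\sum_{v\in\F}vv^\top\succeq Q^{-1}$.
\end{lemma}
\begin{proof}
Let $a$ range over $O(\ell)$ powers of two such that every eigenvalue $\lambda$
of $Q$ has some $a\in[\lambda,2\lambda]$. Then
$\sum_aa(Q+aI)^{-2}\succeq Q^{-1}/5$. The matrix $(Q+aI)^{-1}$ is symmetric and
nonnegative, with row sums at most $1/a$. Let $y$ be its $i$th column. For each
power of two $t\in[t_0,1/a]$, where $t_0=e^{-O(\ell)}$ is sufficiently small,
put
\[
\psi_t(s)=\min\{(s-t)^+,t\},\qquad v=\psi_t(y)/\sqrt t,
\]
with $\psi_t$ applied coordinatewise. Give this candidate $v$ the weight
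$at\le1$.

The function $\psi_t$ is nondecreasing and $1$-Lipschitz with $\psi_t(0)=0$, and
$Q$ is dominant. Hence
\[
\psi_t(y)^\top Q\psi_t(y)\le\psi_t(y)^\top(Q+aI)y=\psi_t(y_i)\le t,
\]
so $v^\top Qv\le1$. For fixed $a$ and $t$, at most $1/(at)$ entries of a row
exceed $t$. The candidates whose support contains a given element therefore have
total weight $O(\ell^2)$. Finally, $y=\sum_t\psi_t(y)$ up to an error of at most
$t_0$ in each coordinate. By the Cauchy--Schwarz inequality, the weighted sum of
$vv^\top$ over all candidates is $\succeq Q^{-1}/O(\ell)$.

Make $\ell^4$ copies of each nonzero candidate, and keep each copy independently
with probability equal to its weight. Since $vv^\top\preceq Q^{-1}$, the matrix
Chernoff bound gives $\sum_{v\in\F}vv^\top\succeq Q^{-1}$. The scalar Chernoff
bound gives overlap $O(\ell^6)\le k$.
\end{proof}

Fix such a family. Its members satisfy $\|v\|_{\Sigma^{-1}}\le\sqrt2$, and hence
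$|v_e|\le\sqrt2\sigma_e$. We call $z$ {\em typical} if
\[
z=x+\sum_{v\in\F}c_vv\qquad\text{with all }|c_v|\le\ell^{-9}.
\]
A point drawn from $\gamma$ is typical except with negligible probability.
Indeed, since $\sum vv^\top\succeq\Sigma/2$, the coefficient vector of least
norm is Gaussian with covariance at most $2I/K^2$.

In what follows, $y=x+\zeta$ with $\zeta\sim N(0,\Sigma)$, and $h$ is the slack
of the base $\bar g=\E g(y)$. Define
\[
D(p)=\E\hat h(y+p)-\E\hat h(y)\qquad(p\in\R^V).
\]

\begin{lemma}\label{lem:sum}
If $\F'\subseteq\F$ and $p=\sum_{v\in\F'}c_vv$ with all $|c_v|\le\ell^{-9}$,
then $D(p)\le\tau|\F'|$.
\end{lemma}
\begin{proof}
The function $D$ is convex, and it vanishes together with its gradient at $0$.
By Lemma~\ref{lem:tail}(iii) and (\ref{eq:setting}), $D(cv)\le\tau$ whenever
$v\in\F$ and $|c|\le2\ell^{-2}$.

Suppose first that $0\le c_v\le2\ell^{-9}$. Let $p^{(m)}$ be the vector whose
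$i$th coordinate is the $m$th largest of the numbers $kc_vv_i$, or zero if
$m>|\F'|$. These vectors arise from the vectors $kc_vv$ by repeatedly replacing
two of them by their maximum and minimum, which does not increase the sum of the
values of $D$. Moreover, $p^{(m)}=0$ for $m>k$, so $p$ is the average of
$p^{(1)},\dots,p^{(k)}$. Therefore
\[
D(p)\le\frac1k\sum_mD(p^{(m)})\le\frac1k\sum_{v\in\F'}D(kc_vv)\le\tau|\F'| .
\]
The case $-2\ell^{-9}\le c_v\le0$ is symmetric. A general $p$ is the average of
one vector of each kind.
\end{proof}

\subsection{The Slack of a Level Set}
The next lemma is the heart of the sampling algorithm. It says that a level set
can have large slack only if elements are dense near its threshold.

\begin{lemma}\label{lem:env}
There is an absolute constant $c_1$ such that, for every typical $z$ and every
$t$,
\[
h([z>t])\le\Lambda^{c_1}E(z,t),\qquad\text{where}\quad
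E(z,t)=\sum_{i\in V}\frac\tau{\tau+|z_i-t|}.
\]
\end{lemma}
\begin{proof}
We may assume that $\min_iz_i\le t<\max_iz_i$. Since $h\le3$, we may also assume
that $|z_i-t|>\tau$ for all $i$. Let $a(s)$ be the average of $h([z>t'])$ over
$t'\in[t-s,t+s]$, and put $\lambda=2^{\sqrt\ell}$. We shall prove that
\begin{equation}\label{eq:rec}
a(s)\le4a(\lambda s)+\tO(\lambda)E(z,t)\qquad\text{for moderate }s\ge\tau .
\end{equation}
This suffices. We have $h([z>t])=a(\tau)$, and
$a(s)\le3(\max_iz_i-\min_iz_i)/s\le E(z,t)$ for a sufficiently large moderate
$s$. So $O(\sqrt\ell)$ applications of (\ref{eq:rec}) prove the lemma.

Fix $s$, and let
\[
U=\{i\mid|z_i-t|\le\lambda s\},\qquad\phi_i=\frac s{s+|z_i-t|}.
\]
Then $|U|\le2\lambda\sum_i\phi_i$ and $\tau\sum_i\phi_i\le sE(z,t)$. Let $p$ be
the sum of those terms $c_vv$ of $z-x$ whose support meets $U$. Write
$P\zeta=\zeta-\E[\zeta\mid(\zeta_i)_{i\in U}]$. This is a linear function of
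$\zeta$ that vanishes on $U$ and is independent of $\zeta-P\zeta$. Its
covariance $\Sigma_0$ satisfies $\Sigma_0\preceq\Sigma$, and $\Sigma-\Sigma_0$
has rank at most $|U|$. We compare $z$ with the random point
\[
z'=x+p+P\zeta,
\]
which agrees with $z$ on $U$. For $|t'-t|\le s\le r\le\lambda s$ we have
\[
[z>t']=\bigl([z'>t']\cap[z>t-r]\bigr)\cup[z>t+r].
\]
Thus $h([z>t'])\le h([z'>t'])+h([z>t-r])+h([z>t+r])$. Averaging over $t'$, $r$,
and $\zeta$ gives
\[
a(s)\le4a(\lambda s)+\frac S{2s},\qquad\text{where}\quad
S=\E\int_{t-s}^{t+s}h([z'>t'])\,dt' .
\]
It remains to show that $S\le\tO(\lambda)\,\tau\sum_i\phi_i$.

Let $\psi$ truncate each coordinate to the interval $[t-s,t+s]$. By
(\ref{eq:slack}), $S=\E\hat h(z')-\E\hat h(z'-\psi(z'))$. Jensen's inequality and
Lemma~\ref{lem:sum} bound the first term:
\[
\E\hat h(z')\le\E\hat h(y+p)\le\E\hat h(y)+k\tau|U|=\tr(H\Sigma)+k\tau|U| .
\]
The equality holds by integration by parts, as $\hat h(y)=\ip{g(y)-\bar g}y$.
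Since $g(y)$ is a base, the second term satisfies
\[
\E\hat h(z'-\psi(z'))\ge\E\ip{g(y)-\bar g}{z'-\psi(z')}=\tr(H\Sigma_0)-T,
\]
where $T=\E\ip{g(y)-\bar g}{\psi(z')}$. By (\ref{eq:setting}),
$\tr(H(\Sigma-\Sigma_0))\le\tau|U|$. Hence
\begin{equation}\label{eq:S}
S\le(k+1)\tau|U|+T .
\end{equation}

To bound $T$, we use the rotation argument of Maurey and Pisier~\cite{Pisier}.
Take an independent copy $\tilde\zeta$ of $\zeta$, and differentiate $g$ along
the path $x+\zeta\cos\vartheta+\tilde\zeta\sin\vartheta$ for
$0\le\vartheta\le\pi/2$. At each time, the position $y'$ and the velocity $\xi$
are independent, with laws $N(x,\Sigma)$ and $N(0,\Sigma)$. In terms of them,
\[
z'=x+p+\cos\vartheta\,P(y'-x)-\sin\vartheta\,P\xi .
\]
We obtain
\begin{equation}\label{eq:T}
T\le\int_0^{\pi/2}\sum_e\int\E_\xi\bigl[\,|\xi_e|\,|\psi(z')_e|\,\bigr]\,
\gamma^\circ(y')\,d\nu_e(y')\,d\vartheta .
\end{equation}

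Let $s_m$ be the standard deviation of $(P\zeta)_m$. It equals the maximum of
$u_m$ over vectors $u$ that vanish on $U$ and have $\|u\|_{\Sigma^{-1}}\le1$. So
each $v\in\F$ whose support misses $U$ has $v_m\le\sqrt2s_m$, and therefore
$|z_m-x_m-p_m|\le s_m$. Similarly, $|p_e|\le\sigma_e$. Fix $e$ and an endpoint
$m\in e$. By Lemma~\ref{lem:tail}(ii) and Gaussian tail bounds, outside a
negligible part of (\ref{eq:T}) we have
\[
|x_e|,\ |\xi_e|,\ |z'_e|\le\tO(\sigma_e),\qquad|z'_m-z_m|\le\tO(s_m).
\]
There, $|\psi(z')_e|\le\min\{2s,|z'_e|\}=\tO(s\sigma_e/(s+\sigma_e))$, and
$\psi(z')_e=0$ unless
\begin{equation}\label{eq:near}
|z'_m-t|\le\tO(s+\sigma_e).
\end{equation}
If (\ref{eq:near}) ever occurs there, then $|z_m-t|\le\tO(s+\sigma_e+s_m)$, that
is, $s/(s+\sigma_e+s_m)=\tO(\phi_m)$. Given $y'$, the coordinate $z'_m$ is
Gaussian with standard deviation $s_m\sin\vartheta$. So (\ref{eq:near}) has
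probability at most $\min\{1,\tO(s+\sigma_e)/(s_m\sin\vartheta)\}$. The integral
of this bound over $\vartheta$ is $\tO((s+\sigma_e)/(s+\sigma_e+s_m))$.
Multiplying the estimates, we find that the pair $e$ contributes
$\tO(w_e\sigma_e^2\phi_m)$ to (\ref{eq:T}). This holds for both endpoints, so up
to a negligible error,
\[
T\le\tO(1)\sum_{e=\{i,j\}}w_e\sigma_e^2\min\{\phi_i,\phi_j\}.
\]

For any $X\subseteq V$, the matrix $\sum_{e\subseteq X}w_eb_eb_e^\top$ has rank
at most $|X|$ and is $\preceq\tau\Sigma^{-1}$. Hence
$\sum_{e\subseteq X}w_e\sigma_e^2\le\tau|X|$. Integrating this over the level
sets of $\phi$ gives $T\le\tO(\tau)\sum_i\phi_i$. The negligible error is
absorbed because $1/\phi_i$ is moderate. With (\ref{eq:S}), this proves
(\ref{eq:rec}).
\end{proof}

The base $\bar g$ is not available to the algorithm, so we transfer the bound to
$g_0=g(x)$ and its slack $h_0$. Number the elements $1,\dots,n$ in the order
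that generates $g_0$. Then $h_0$ vanishes on every initial segment. From now on
we abbreviate $[y>0]$ to $[y]$, and $y$ is no longer a sample from
$\gamma^\circ$.

Compute the extreme bases $g_1,\dots,g_{2\ell^2+1}$ at independent points drawn
from $\gamma^\circ$. Put $q(y)=0$ if $[y]$ is $\emptyset$ or $V$, and otherwise
\[
q(y)=4\Lambda^{c_1}E(y,0)+\Bigl(\med_{a\ge1}g_a([y])-g_0([y])\Bigr)^+,
\]
where $\med$ denotes the median. Computing $q$ takes no further evaluations.

\begin{lemma}\label{lem:q}
Let $z$ be drawn from $\gamma$, and put $Z_0=n\tau\Lambda^{c_1+1}$. Except with
negligible probability, $h_0([z>t])\le q(z-t\one)$ for all $t$, and
$\int q(z-t\one)\,dt\le Z_0$.
\end{lemma}
\begin{proof}
For a fixed $X$, the numbers $f(X)-g_a(X)$ with $a\ge1$ are independent and
nonnegative, with mean $h(X)$. By the Markov and Chernoff bounds, their median
is at most $4h(X)$ except with negligible probability. Apply this to the level
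sets of $z$. Together with Lemma~\ref{lem:env}, it gives the first claim.

Between the least and the largest coordinate of a typical point, the integral of
$E$ is $O(n\tau\ell)$. The second term of $q(y)$ is at most $h_0([y])$, because
each $g_a$ is a base. So its integral is at most $\hat h_0(z)$. Since $g_0$ is a
subgradient at $x$,
\[
\hat h_0(z)\le\hat f(z)+\hat f(2x-z)-2\hat f(x)\le\hat h(z)+\hat h(2x-z).
\]
Both $z$ and $2x-z$ are typical, so Lemma~\ref{lem:env} bounds the right-hand
side by $O(n\tau\ell\Lambda^{c_1})$.
\end{proof}

\subsection{Sampling Exchanges}
A {\em trial} returns either one object or nothing. We say that it {\em samples}
a measure if the distribution of the returned object is within negligible total
variation distance of that measure. The family $\F$ and the bases $g_a$ are
shared by all trials. The statements below hold for all but a negligible
fraction of their choices, and once they are fixed, the trials are independent.

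Let $\bar\gamma(y)=\int\gamma(y+t\one)\,dt$. This is a Gaussian density modulo
$\one$. Draw $z$ from $\gamma$, and then draw $t$ with the sub-probability
density $q(z-t\one)/Z_0$. By Lemma~\ref{lem:q}, the point $y'=z-t\one$ samples
\begin{equation}\label{eq:draw}
\bar\gamma(y')q(y')\,dy'/Z_0 .
\end{equation}

Put $\varsigma=1/(K\ell^2)$. We call $u$ {\em short} if
$\|u-c\one\|_{\Sigma^{-1}}=O(\varsigma)$ for some $c$. Given a moderate number
of short vectors, except with negligible probability each of them satisfies
$|\ip{\nabla\log\bar\gamma(y')}u|=O(1/\ell)$. In that case $\bar\gamma$ changes
by a factor of at most $2$ when $y'$ is moved by a bounded combination of them.

In the next two proofs we ignore the $y'$ for which this property or
Lemma~\ref{lem:q} fails. Such points also carry negligible mass under the target
measures. Indeed, those measures have moderate second moments along the lines
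$z+\R\one$, and a shift by a short vector has a likelihood ratio with bounded
second moment, so the Cauchy--Schwarz inequality applies.

For $v\ge0$, define $\Delta_v(y)=h_0([y+v])-h_0([y])$.

\begin{lemma}\label{lem:pair}
Let $\U$ be a family of nonnegative short vectors with overlap $k'=\tO(1)$, and
put $Z_1=4k'Z_0$. There is a trial with $O(\log n)$ evaluations that samples
pairs $(v,y)\in\U\times\R^V$ with density $\bar\gamma(y)|\Delta_v(y)|/Z_1$.
\end{lemma}
\begin{proof}
Toss a fair coin to decide whether to look for $\Delta_v(y)>0$ or for
$\Delta_v(y)<0$. In the first case, draw $y'$ from (\ref{eq:draw}) and let
$X=[y']$. Put
\[
\pi_i=h_0(X\cap\{1,\dots,i\})-h_0(X\cap\{1,\dots,i-1\}).
\]
These numbers are nonnegative, by submodularity and because $h_0$ vanishes on
initial segments. They sum to $h_0(X)\le q(y')$. By binary search, choose $i$
with probability $\pi_i/q(y')$. Choose each $v\in\U$ with $v_i>0$ with
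probability $1/k'$. Let $y=y'-v$ and $I=X\setminus[y]$.

We next split $\Delta_v(y)^+$ into amounts $\pi'_m\in[0,\pi_m]$ supported on
$I$. Put $X_m=[y]\cup(I\cap\{1,\dots,m\})$. Give an interval
$\{m+1,\dots,m'\}$ the value $h_0(X_{m'})-h_0(X_m)$. This value is additive, and
it equals $\Delta_v(y)$ on the whole of $V$. On a singleton $\{m\}$ it is zero
if $m\notin I$, and at most $\pi_m$ if $m\in I$, by submodularity. Pass the
amount $\Delta_v(y)^+$ down a balanced binary tree of intervals. Each node gives
its left child as much as it can, up to the positive part of that child's value,
and gives the rest to its right child. By induction, no node receives more than
the positive part of its value. Let $\pi'_m$ be the amount that reaches
$\{m\}$. Any one of these amounts can be computed with $O(\log n)$ evaluations.

Return $(v,y)$ with probability
$(\pi'_i/\pi_i)\cdot\bar\gamma(y)/(2\bar\gamma(y'))$. Summing over $i\in I$, we
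see that the density of the result is $\bar\gamma(y)\Delta_v(y)^+/(4k'Z_0)$.

In the second case, take $y=y'$, $X=V\setminus[y]$, and $I=[y+v]\setminus[y]$.
Apply the same procedure to the submodular function $Y\mapsto h_0(V\setminus Y)$,
with the numbering reversed and with $X\setminus I$ as the set $X_0$. This
produces the negative part of $\Delta_v(y)$.
\end{proof}

\begin{lemma}\label{lem:edge}
For a known $Z=n\tau\Lambda^{O(1)}$, there is a trial with $O(\log n)$
evaluations that samples pairs $(e,y)$ from the measure
$\sigma_e^2\gamma(y)\,d\nu_e(y)/Z$.
\end{lemma}
\begin{proof}
We first construct directions that separate every pair. For $v\in\F$, a power of
two $s$, and a positive integer multiple $c$ of $s$, define $u$ by
\[
u_i=\varsigma(s-|v_i-c|).
\]
Let $u^+$ and $u^-$ be its positive and negative parts, both taken nonnegative.
They have disjoint supports. Both are short, because they are
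$\varsigma$-Lipschitz functions of $v$ and $Q$ is dominant. Let $s$ range over
$O(\ell)$ consecutive powers of two, and keep the vectors with $u^+\ne0$. The
family of the $u^+$ then has overlap $\tO(1)$.

For $e=\{i,j\}$, put $m_e=\sum_u(u_i^+u_j^-+u_j^+u_i^-)$. We claim that
\begin{equation}\label{eq:cover}
m_e\ge\sigma_e^2/\Lambda .
\end{equation}
By Lemma~\ref{lem:frame}, $\sum_vv_e^2\ge\sigma_e^2/2$, and at most $2k$ terms
are nonzero. So some $v$ has, say, $v_i-v_j=r\ge\sigma_e/(2\sqrt k)$. Take
$s\in(r/16,r/8]$, and let $c$ be the multiple of $s$ nearest to $v_i$. Then
$u_i\ge\varsigma s/2$ and $u_j\le-\varsigma s$, which proves (\ref{eq:cover}).

Given $u$ and $y$, let $I=[y+u^+]\setminus[y]$ and $I'=[y+u^-]\setminus[y]$. For
$i\in I$ and $j\in I'$, put
\[
y^{ij}=y-(y_i/u_i^+)\,u^+-(y_j/u_j^-)\,u^- .
\]
The coordinates $i$ and $j$ of this point are zero. Order $I$ by the times
$-y_i/u_i^+\in[0,1)$ and $I'$ by the times $-y_j/u_j^-\in[0,1)$. Then $[y^{ij}]$
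consists of $[y]$, the predecessors of $i$ in $I$, and the predecessors of $j$
in $I'$. The capacities $\beta_{ij}(y^{ij})$ are therefore the second
differences of an array of function values. Their sum over any block of
consecutive rows and columns takes four evaluations, and their total is
\[
N_u(y)=\Delta_{u^+}(y)-\Delta_{u^+}(y+u^-).
\]

The trial is as follows. Obtain $(u^+,y')$ from Lemma~\ref{lem:pair}. Set $y=y'$
or $y=y'-u^-$, each with probability $1/2$. If $N_u(y)>0$, choose $(i,j)$ with
probability $\beta_{ij}(y^{ij})/N_u(y)$ by two binary searches. With
$e=\{i,j\}$, accept with probability
\[
\frac{N_u(y)}{|\Delta_{u^+}(y)|+|\Delta_{u^+}(y+u^-)|}\cdot
\frac{\bar\gamma(y^{ij})}{2\bar\gamma(y')}\cdot\frac{\sigma_e^2}{\Lambda m_e}.
\]
Adding the two ways in which $y$ arises, we see that $(u,y,i,j)$ is accepted
with density $\beta_e(y^{ij})\bar\gamma(y^{ij})\sigma_e^2/(4\Lambda Z_1m_e)$.

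For fixed $(u,i,j)$, change variables from $y$ to the two times and the other
$n-2$ coordinates of $\tilde y=y^{ij}$. The Jacobian is $u_i^+u_j^-$.
Integrating out the times, and summing over $u$ and over the two orders of $e$,
cancels $m_e$. So $(e,\tilde y)$ has density
$\sigma_e^2\beta_e(\tilde y)\bar\gamma(\tilde y)/Z$, where $Z=4\Lambda Z_1$.
Finally, draw $t$ with density $\gamma(\tilde y+t\one)/\bar\gamma(\tilde y)$ and
return $(e,\tilde y+t\one)$.
\end{proof}

\begin{lemma}\label{lem:grad}
Let $g^*=\int g(z)\gamma(z)\,dz$. With $2N$ trials we can estimate $g^*$ to
within $n\tau\Lambda^{O(1)}/\sqrt N$ in the norm $\|\cdot\|_\Sigma$.
\end{lemma}
\begin{proof}
For $v\in\varsigma\F$, let $\Gamma(a)=\int\bar\gamma(y)h_0([y+av])\,dy$. By
(\ref{eq:slack}), $\Gamma(a)=\int\hat h_0(z+av)\gamma(z)\,dz$, so
$\Gamma'(0)=\ip{g^*-g_0}v$. We also have
\[
\int\bar\gamma\,\Delta_v\,dy=\Gamma(1)-\Gamma(0),\qquad
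\int\ip{\nabla\bar\gamma}v\Delta_{av}\,dy=\Gamma'(0)-\Gamma'(a).
\]
Integrating the second identity over $a$ and adding the first gives
\[
\ip{g^*-g_0}v=\int\bar\gamma\,\Delta_v\,dy
+\int_0^1\!\!\int\bar\gamma\,\ip{\nabla\log\bar\gamma}v\,\Delta_{av}\,dy\,da .
\]
Apply Lemma~\ref{lem:pair} once to $\varsigma\F$, and once to $a\varsigma\F$
with $a$ uniform in $[0,1]$. Record
$Z_1\operatorname{sign}\Delta_v(y)$ and
$Z_1\ip{\nabla\log\bar\gamma(y)}v\operatorname{sign}\Delta_{av}(y)$,
respectively, in the coordinate of the direction returned. Up to negligible
errors, this is an unbiased estimate of the vector $(\ip{g^*-g_0}v)_v$, and its
norm is $O(Z_1)$. The average of $N$ such estimates has error
$\tO(Z_1/\sqrt N)$. Recover $g^*-g_0$ by least squares. This is a linear map,
and $\sum_vvv^\top\succeq\varsigma^2\Sigma/2$, so the error in
$\|\cdot\|_\Sigma$ is larger by a factor of at most $\sqrt2/\varsigma$.
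\end{proof}

\subsection{The Estimates}
\begin{proof}[Proof of Lemma~\ref{lem:est}]
For each $j=0,\dots,J$, apply the preceding lemmas with
$\Sigma=r_{j+1}^2CC^\top$, with $\tau=4\Lambda^{j+1}\delta$, and with
$Q/r_{j+1}^2$ in place of $Q$. Then $\gamma=\gamma_j$, and (\ref{eq:setting})
holds by Lemma~\ref{lem:smooth}(i). The key point is that
$p_j\tau/\delta\le4\Lambda$, so that
\[
Z':=p_jZ/\delta\le n\Lambda^{O(1)} .
\]
We average over $N=n\Lambda^c$ trials at each level, where $c$ is a sufficiently
large constant, and add the results for the levels. A trial that returns nothing
contributes zero. The contributions of the quadratic term of $F$ are computed
exactly. Write $c_e=C^\top b_e$, so that $\sigma_e=r_{j+1}\|c_e\|$.

(i) Level $j$ contributes $p_jC^\top g^*/\delta$ to $\theta$. By
Lemma~\ref{lem:grad}, we can estimate it to within $n\Lambda^{O(1)}/\sqrt N$.

(ii) For a sample $(e,y)$ from Lemma~\ref{lem:edge}, take the matrix
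$Z'r_j^2c_ec_e^\top/\sigma_e^2$. It is positive semidefinite with norm at most
$Z'$. Its mean is $p_jr_j^2C^\top H_jC/\delta\preceq2I$, so its second moment is
$\preceq2Z'I$. The average therefore has error $\tO(\sqrt{Z'/N})$. The resulting
$Q'$ is a nonnegative combination of $I$ and the matrices $b_eb_e^\top$, and
hence is dominant.

(iii) For a sample $(e,y)$, take the vector
$Z'c_e\ip{c_e}{u+BC^{-1}(y-x)}/\sigma_e^2$. By (\ref{eq:hess}), its mean is the
contribution of $\hat f$ at level $j$ to the $u$-component of
$\nabla^2\Phi(0)w$. By Lemma~\ref{lem:tail}(ii), its norm is $\tO(Z'\|w\|)$
except with negligible probability. Its second moment is at most $Z'$ times the
right-hand side of (\ref{eq:hess}), and hence is $\tO(Z'\|w\|^2)$. The average
has error $\tO(\sqrt{Z'/N})\|w\|$.

For large $c$, these errors are within the required bounds. The bases $g_a$ take
$\tO(n)$ evaluations in one round. The trials take $O(\log n)$ evaluations each
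and run in parallel. Constructing $\F$ takes $O(\ell)$ matrix inversions and
$\tO(n^2)$ further operations, and $|\F|\le kn$. A trial takes $\tO(n)$
operations, apart from a constant number of products of a vector with matrices
that are common to all trials. We perform these products in batches of $n$. The
total is $n^\omega\Lambda^{O(1)}$ operations.
\end{proof}

\section{Concluding Remarks}\label{sec:cr}
Theorem~\ref{th:int} applies to any problem that reduces to minimizing a
polynomially bounded submodular function. For example, a minimum $s$--$t$ cut in
a directed graph or hypergraph on $n$ vertices, with integer weights of
polynomial total, can be found with $n^{3/2+o(1)}$ cut queries. By the min-max
theorem of Edmonds~\cite{Edm}, the largest size of a common independent set of
two matroids on $n$ elements can be computed in $n^{1/2+o(1)}$ rounds of rank
queries.

The natural goal is a bound of about $n^{3/2}$ evaluations for arbitrary
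function values, and we have not reached it. The obstacle is the chain of noise
levels. Each level is controlled by the next one, and the last by the bound on
$|f|$, so the number of levels grows with $\log M$. It remains open whether the
dependence on $M$ can be made polylogarithmic, and whether there is a strongly
polynomial algorithm with $O(n^{2-c})$ evaluations. Such an algorithm could not
keep our bound on the number of rounds, since $\Omega(n/\log n)$ rounds are
necessary for unrestricted values~\cite{CGJS22}.

We also do not know whether the exponent $3/2$ is optimal, or whether a
deterministic algorithm can attain it. The best lower bound on the number of
evaluations is $\Omega(n\log n)$, for deterministic algorithms~\cite{CGJS22}.

\end{document}
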